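# Non-perturbative quantum line operators from Toda Lax pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the quantum Wilson lines of the Lax connection of Euclidean Toda field theory at real coupling, for all finite and affine root systems. The construction is in the continuum and uses no expansion in $\hbar$ or in the Toda couplings. For $\hbar$ below a threshold independent of these couplings and of the spectral parameters, we prove that the path ordered series converges and that the lines can be deformed and fused. A crossing can be moved if and only if it carries a quantum group intertwiner. This replaces Saidi's one loop amplitude by the exact R-matrix. In the affine case we obtain commuting transfer matrices, holomorphic on $\mathbb C^\times$. In the conformal case a loop around a vertex operator is a Weyl character, and closed braids give Reshetikhin–Turaev invariants.

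## 1 Introduction

The Yang–Baxter equation says that a line can be moved across the crossing of two others. In the 4d gauge theory of Costello, Witten and Yamazaki (CWY) these are Wilson lines [2]. Saidi [1] proposed to obtain such lines in Liouville and Toda theory from the Lax pair. He identified the pair with a constrained CWY connection, wrote down its path ordered exponential, and computed the exchange of one gluon between crossing lines. His constraints were imposed by hand and his line operators were formal.

The classical half of this programme has since been carried out. Lax connections arise from surface defects in the 4d theory [3], and Toda models were obtained in this way in [4, 5].

The quantum half is less complete. Bazhanov, Lukyanov and Zamolodchikov quantised the monodromy at imaginary coupling [6], and the underlying quantum group of non-local currents goes back to [7]. The closest works to ours are those of Runkel [8] and of Bücher and Runkel [9]. They found the algebraic condition under which a line carrying holomorphic and antiholomorphic fields commutes with the Hamiltonian. They work with formal series and explicitly leave convergence aside. At real coupling the higher terms of those series diverge, and a lattice is used instead [10]. In conformal Toda theory, quantum holonomies have been defined indirectly, as Verlinde operators on conformal blocks [11, 12].

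In this paper we define the Wilson lines directly in the probabilistic path integral [13–15] and prove that they exist. The algebraic cancellation behind their deformation invariance is that of [7–9]. The new ingredient is analytic. We leave the bulk interaction unexpanded and show that it screens the fields on the line at every scale, strongly enough to make the whole series converge. To our knowledge this is the first such construction at real coupling, even for the Liouville and sinh-Gordon models.

Section 2 recalls the Lax connection and examines the kernel of [1]. Section 3 describes the quantum field. Section 4 defines the lines and states the theorem. Section 5 proves convergence, and Section 6 treats deformations and crossings. Section 7 contains comments, and Section 8 is an appendix with an electrostatic estimate.

## 2 Lax pairs and line operators: an overview

### 2.1 The classical connection

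Let $\alpha_a$, $a\in I$, be the simple roots of a finite root system in a Euclidean space $\mathfrak h$, or the projections to $\mathfrak h$ of the simple roots of an affine one. In the affine case their only linear relation is $\sum n_a\alpha_a=0$, with $n_a>0$.

We work on the cylinder $w=x+it$, $x\in\mathbb R/2\pi\mathbb Z$, and put $z=e^{iw}$. The action is
$$S=\frac1{2\pi\hbar}\int|\nabla\phi|^2+\sum_a\mu_a\int e^{2\alpha_a\cdot\phi},\qquad \mu_a>0 .$$
Let $H$ be the weight operator, let $e_a^\pm$ shift weights by $\pm\alpha_a$, and put $d\phi^*=\partial_x\phi\,dt-\partial_t\phi\,dx$. If $[e_a^+,e_b^-]=\delta_{ab}\pi\hbar\,\alpha_a\cdot H$, the field equation is the flatness of $d-L$, where
$$L=-i\,d\phi^*\cdot H+\sum_a\mu_a^{1/2}e^{\alpha_a\cdot\phi}\,(e_a^+dw+e_a^-d\bar w).\tag{2.1}$$
This is the pair of [1] in the symmetric gauge, with the sign of the coupling that makes $S$ bounded below.

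### 2.2 The one loop kernel

For $sl(2)$, the projectors of [1] map onto the spans of $\{h,E^+\}$ and of $\{E^-\}$. The kernel of [1, §6] is therefore $r(\zeta)=E^+\otimes E^-/\zeta$. It gives
$$[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=-\frac{E^+\otimes h\otimes E^-}{\zeta_{12}\zeta_{23}}\neq0 .$$
So it cannot be the first order of a solution of the Yang–Baxter equation, and the crossing has to be determined anew.

## 3 The quantum Toda field

### 3.1 Chaos measures

Let $\xi$ be the $\mathfrak h$-valued Gaussian field whose orthonormal components are independent with covariance $\frac\hbar2G$, where
$$G(w,w')=\log\frac{\max(|z|,1)\max(|z'|,1)}{|z-z'|}.$$
Let $M_a(dy)={:}e^{2\alpha_a\cdot\xi(y)}{:}\,d^2y$ be the Gaussian multiplicative chaos with mean $d^2y$. For small $\hbar$ we use three standard facts [16].

- **Girsanov.** Weighting by $M_a(dy)$ multiplies each $M_b$ by $e^{2\hbar\alpha_a\cdot\alpha_bG(y,\cdot)}$.
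- **Markov property.** For disjoint discs in $t>0$, the field is a sum of independent Dirichlet fields in the discs and an independent field harmonic in them.
- **Negative moments.** Under the chaos of a Dirichlet field in a disc, the mass of the concentric half disc has negative moments of all orders. By conditional Jensen they increase with $\hbar$, so the bounds are uniform for small $\hbar$.

For weights $U=(U_a)$ with non-negative real part, put
$$Z(U)=\mathbb E\exp\Big(-\sum_a\int U_a\,dM_a\Big).$$
Then $|Z|\le1$. For integrable weights, Girsanov's formula gives
$$Z(U')-Z(U)=-\sum_a\int d^2y\,(U_a'-U_a)(y)\int_0^1 d\theta\;Z\Big(\big(U_b^\theta\, e^{2\hbar\alpha_a\cdot\alpha_bG(y,\cdot)}\big)_b\Big),\tag{3.1}$$
where $U^\theta=(1-\theta)U+\theta U'$. In particular $Z$ is Lipschitz on $L^1$.

### 3.2 Backgrounds

A *background* is a family $U_a\ge0$ with $\int U_adM_a<\infty$ almost surely, such that on a strip $\mathcal S=\{T\le t\le T'\}$ with $T\ge0$,
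$$U_a=\mu_a\exp\big(\hbar|\alpha_a|^2t+2\alpha_a\cdot h\big).\tag{3.2}$$
Here $h$ is an $\mathfrak h$-valued function, harmonic near $\mathcal S$. The factor $e^{\hbar|\alpha_a|^2t}$ converts Wick ordering to that of the flat cylinder. There are two main examples.

**1) Conformal Toda theory on the sphere** [13, 14]. Put $\gamma=\sqrt{2\hbar}$ and $Q=\gamma\rho+2\rho^\vee/\gamma$, with $\rho,\rho^\vee$ the Weyl vectors. A correlator of vertex operators $V_{\eta_\nu}(z_\nu)$ is an explicit factor times
$$\int_{\mathfrak h} d\phi_0\;e^{\frac2\gamma(\sum\eta_\nu-2Q)\cdot\phi_0}\,Z(U).\tag{3.3}$$
For $|z|<1$, formula (3.2) holds with
$$h=\phi_0-\tfrac\gamma2\Big(Qt+\sum_\nu\eta_\nu\log|z-z_\nu|\Big).$$
The Seiberg bounds require that $\alpha_a\cdot(Q-\eta_\nu)>0$ and that $\sum\eta_\nu-2Q$ have positive coefficients on the simple roots. The strip is any round annulus free of insertions, scaled into the unit disc.

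**2) Affine Toda theory on the cylinder**, with the interaction restricted to a finite range of $t$ containing $\mathcal S$, and with insertions outside $\mathcal S$. The zero mode $\phi_0$ in $h$ is again integrated against an exponential. See [15] for sinh-Gordon.

Inserting a line will mean replacing $Z(U)$ by the quantity $W$ defined next.

## 4 From the Lax pair to quantum lines

### 4.1 Modules and diagrams

Put $q=e^{i\pi\hbar}$. A line carries a finite dimensional weight module on which
$$[e_a^+,e_b^-]=\delta_{ab}\sin(\pi\hbar\,\alpha_a\cdot H).\tag{4.1}$$
We take modules of the quantum group, or of the quantum loop algebra, with $e_a^\pm$ equal to $\sin^{1/2}(\pi\hbar|\alpha_a|^2/2)$ times the Chevalley generators. If their matrices are regular at $q=1$, then $\|e_a^\pm\|=O(\sqrt\hbar)$. In the affine case a spectral parameter $\zeta\in\mathbb C^\times$ replaces $e_0^\pm$ by $\zeta^{\pm1}e_0^\pm$. Tensor products are formed with Jimbo's coproduct [17],
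$$\Delta e_a^\pm=\sum_j q^{\frac12\sum_{j'\ne j}\operatorname{sgn}(j-j')\,\alpha_a\cdot H_{j'}}\;e^\pm_{a,j}.\tag{4.2}$$

A *diagram* consists of periodic strands $t=f_j(x)$ in $\mathcal S$, with $f_1\le\dots\le f_m$, and finitely many *junctions* at distinct abscissae. Between these abscissae the strands are disjoint, are $C^2$, and carry modules.

At a junction some consecutive strands meet transversally at a point. A weight preserving map $J$ is inserted there, from the tensor product of the incoming modules to that of the outgoing ones. A crossing is the case $J:V\otimes V'\to V'\otimes V$.

A diagram has *size at most* $\Lambda\geq1$ if $\Lambda$ bounds all of the following:

- the numbers of strands and junctions;
- $T'-T$, $|f_j'|$, $|f_j''|$, and the inverse distance from the strands to $\partial\mathcal S$;
- the dimensions and weights of the modules, and $\|e_a^\pm\|/\sqrt\hbar$ at $\zeta=1$.

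Below, $C$ and $c$ denote positive constants depending only on $\Lambda$ and the root system.

### 4.2 Building the line operator

A *configuration* consists of $n$ points $u_k=x_k+if_{j_k}(x_k)$ with $0<x_1<\dots<x_n<2\pi$, signs $s_k=\pm$, roots $\beta_k=\alpha_{a_k}$, and a periodic weight $\lambda_j(x)$ on each strand. The weight on strand $j_k$ jumps by $s_k\beta_k$ at $u_k$. Otherwise weights change only at junctions, where their sum is conserved. Hence $\sum s_k\beta_k=0$.

Let $\mathcal M$ be the trace of the product of the $e^{s_k}_{a_k,j_k}$, the junction maps and the projectors on these weights, with larger $x$ to the left.

The Cartan part of (2.1) shifts the field by an imaginary amount, proportional to
$$\Theta(y)=\sum_j\oint\lambda_j\;d\arg\big(z_j(x)-z_y\big).$$
Here $z_j(x)$ and $z_y$ are the $z$-coordinates of the strand and of $y$.

Let $A(w)=\arctan(\cot\frac x2\tanh\frac t2)$. This even periodic function equals $\arg\sin\frac w2$ for $0<x<2\pi$, and it jumps by $\pi\operatorname{sgn}t$ at $x=0$. Put $\bar\lambda=\frac1{2\pi}\sum_j\oint\lambda_jdx$. Integration by parts gives
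$$\Theta(y)=\pi\bar\lambda-\sum_ks_k\beta_kA(u_k-y)+\pi\sum_j\operatorname{sgn}\big(t_y-f_j(x_y)\big)\lambda_j(x_y).\tag{4.3}$$
At $u_k$ we omit the self terms:
$$\Theta_k=\pi\bar\lambda-\sum_{l\ne k}s_l\beta_lA(u_l-u_k)+\pi\sum_{j\ne j_k}\operatorname{sgn}(j_k-j)\lambda_j(x_k).\tag{4.4}$$
Now define
$$\Phi=\sum_k\beta_kG(u_k,\cdot)+i\Theta,\qquad Z[\Phi]=Z\big((U_ae^{\hbar\alpha_a\cdot\Phi})_a\big),$$
$$P=e^{-i\sum_j\oint\lambda_j\cdot dh^*}\prod_kU_{a_k}(u_k)^{1/2}e^{\frac{i\hbar}2\beta_k\cdot\Theta_k}\prod_{k<l,\ s_k=s_l}e^{\hbar\beta_k\cdot\beta_lG(u_k,u_l)}.$$
With $v_k=1+is_kf'_{j_k}(x_k)$, the amplitude of the diagram is
$$W=\sum_{n\ge0}W_n,\qquad W_n=\sum_{\text{labels}}\int\mathcal M\,P\,Z[\Phi]\prod_kv_k\,dx_k .\tag{4.5}$$

We take (4.5) as the definition. It is the Wick ordered Dyson expansion of the traced holonomy of (2.1) at $\phi=h+\xi$. The factor $P$ collects the contractions among the fields on the lines, and $\Phi$ collects their contractions with the bulk.

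The factor $Z[\Phi]$ must not be expanded. If the $2n$ points of the word $(e^+e^-)^n$ cluster at scale $\ell$, then $|P|$ grows like $\ell^{-\hbar|\alpha|^2n(n-1)}$, which is not integrable for large $n$.

The integrand has three elementary properties.

**i) Bounded phase.** Along a $C^2$ piece of a strand, the derivative of the argument is $O\big(1+b/(b^2+(x-x_y)^2)\big)$, where $b$ is the vertical distance from $y$ to a $C^2$ extension of the piece. Thus $|\Theta|\le C$. We take $\hbar$ so small that $\hbar|\alpha_a\cdot\Theta|\le\pi/3$. The real part of each weight in $Z[\Phi]$ is then at least half its modulus.

**ii) Holomorphy.** Write $\log^+=\log$ and $\log^-=\overline{\log}$. We have $\sum s_k\beta_k=0$ and, locally,
$$\pi\bar\lambda=\text{const}-\tfrac12\sum s_l\beta_lx_l,\qquad \arg(z_k-z_l)=A(u_k-u_l)+\tfrac12(x_k+x_l)+\text{const}.$$
So, up to a locally constant term,
$$\log P=\sum_k\Big[\beta_k\cdot(h+is_kh^*)(u_k)+\tfrac\hbar2|\beta_k|^2(t_k-is_kx_k)\Big]-\hbar\!\!\sum_{k<l,\ s_k=s_l}\!\!\beta_k\cdot\beta_l\log^{s_k}(z_k-z_l).$$
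Similarly, $\Phi(y)+\sum\beta_k\log^{s_k}(z_k-z_y)$ does not change as long as no strand crosses $y$. Both expressions depend on the strands only through the $u_k$. They are holomorphic in $u_k$ for $s_k=+$ and antiholomorphic for $s_k=-$.

**iii) Continuity.** When points on different strands exchange their abscissae, the jump of $A$ in (4.4) cancels the jump of the last sum, and the two matrices commute. The integrand is also continuous when a point passes the abscissa of a junction in which its strand takes no part. By cyclicity of the trace, $x=0$ plays no special role.

### 4.3 Main result

**Theorem.** *For every finite or affine root system and every $\Lambda$ there is $\hbar_0>0$ such that the following holds for $0<\hbar<\hbar_0$, all backgrounds, and all diagrams of size at most $\Lambda$.*

**(a)** *The integrals and the series (4.5) converge absolutely, locally uniformly in the spectral parameters $\zeta\in\mathbb C^\times$. In both examples of §3.2 the zero mode integral of $W$ converges.*

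**(b)** *Suppose the junction maps are intertwiners. Let $\mathbb V$ be the tensor product of the modules at $x=0$, and let $B\in\operatorname{End}\mathbb V$ be the ordered product of the junction maps. Then $W$ equals the amplitude of a single circle $t=t_0$ carrying $\mathbb V$ and $B$, for any $t_0$ at distance at least $1/\Lambda$ from $\partial\mathcal S$ inside $\mathcal S$.*

**(c)** *Conversely, let $J:V\otimes V'\to V'\otimes V$ preserve weights. Consider two-strand diagrams with $J$ and two further arbitrary junctions, all at the same height. If their amplitudes are independent of the abscissa of $J$ in every background, then $J$ is an intertwiner.*

**(d)** *In the finite case, suppose (3.2) holds for all $t\ge T$, with $h+pt$ bounded and $\alpha_a\cdot p>0$ for all $a$. Then, in the situation of (b),*
$$W=\operatorname{Tr}_{\mathbb V}\big(B\,e^{-2\pi i\,p\cdot H}\big)\,Z(U).\tag{4.6}$$

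## 5 Convergence of the line operators

Let $g_k=x_{k+1}-x_k$ be the gaps, indexed cyclically, and put
$$d_k=g_k+g_{k+1}+g_{k+2},\qquad \Omega=\sum_k\big|\log(g_{k+1}/g_k)\big|.$$
Note that $\sum d_k=6\pi$. Terms with fewer than two points are bounded trivially.

### 5.1 Screening by the bulk

**Lemma 1.** *Choose $\theta_k\in[0,1]$ so that the sum of $(1-\theta_k)\beta_k$ over any interval of any strand is bounded by $C$. Put $N=\sum(1-\theta_k)\beta_k$ and fix $w_0\in\mathcal S$. Then*
$$|P\,Z[\Phi]|\le C_h\,C^n\,e^{C\hbar\Omega}\;e^{N\cdot h(w_0)+\hbar T|N|^2/4}\prod_k\mu_{a_k}^{(1-\theta_k)/2}d_k^{-\theta_k},\tag{5.1}$$
*where $C_h$ depends only on $\Lambda$, the roots and $\sup_{\mathcal S}|\nabla h|$. The strands need not be disjoint.*

*The bound also holds if one point is a double point, that is, the limit of two points with root $\alpha_a$ and opposite signs. It is then counted as one point with $\beta=2\alpha_a$, $s=0$, $\theta=0$ and factor $\mu_a$.*

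*Proof.* **Step 1: discs.** Each $k$ chooses the largest of $g_k,g_{k+1},g_{k+2}$. A gap is chosen at most three times. Cut each gap into thirds and give a different third to each $k$ that chose it.

Let $D_k$ be the disc centred on strand $j_k$ above the middle of this third, with radius equal to the gap divided by $100\Lambda$. These discs lie in $\mathcal S$, are disjoint, and avoid all $u_l$. The radius of $D_k$ is comparable to $d_k$, and its distance from $u_k$ is at most $Cd_k$.

Let $D_k'$ be the concentric half disc. Property (i) and the inequality $e^{-Y/2}\le Y^{-\theta/2}$ give
$$|Z[\Phi]|\le\mathbb E\prod_k\mathcal A_k^{-\theta_k/2},\qquad \mathcal A_k=\int_{D_k'}U_{a_k}e^{\hbar\beta_k\cdot\operatorname{Re}\Phi}\,dM_{a_k}.$$

**Step 2: decoupling.** Write $\xi=\xi^0+\sum\xi_k$ by the Markov property. The covariance $\frac\hbar2G^0$ of $\xi^0$ satisfies $G^0=G$ between different discs, and $G^0=T-\log d_k+O(1)$ on $D_k'\times D_k'$.

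Let $m_k$ be the mass of $D_k'$ under the chaos of $2\beta_k\cdot\xi_k$, and let $\omega_k$ be this chaos on $D_k'$ divided by $m_k$. Jensen's inequality gives
$$\mathcal A_k\ge c\,\mu_{a_k}\,d_k^{\hbar|\beta_k|^2}\,m_k\exp\int\beta_k\cdot\big(2h+2\xi^0+\hbar\operatorname{Re}\Phi\big)\,d\omega_k .$$
The exponent is linear in $\xi^0$, so the expectation over $\xi^0$ is Gaussian.

**Step 3: electrostatics.** Introduce charges in $\mathfrak h\oplus\mathfrak h$. Place $(\beta_k,s_k\beta_k)$ at $u_k$, and spread $(-\theta_k\beta_k,0)$ according to $\omega_k$. Let $\mathcal E$ be the sum of their mutual energies, over unordered pairs of distinct charges, for the kernel $G$.

The pair factors of $P$ and the mutual terms from Step 2 combine to $e^{\hbar\mathcal E/2}$. Up to a factor $C$, the remaining contribution of each $k$ is
$$\mu_{a_k}^{(1-\theta_k)/2}\,e^{\beta_k\cdot(h(u_k)-\theta_k\int h\,d\omega_k)}\;e^{\hbar|\beta_k|^2T/2}\;d_k^{-\hbar\theta_k|\beta_k|^2/2}\,\big(e^T/d_k\big)^{\hbar\theta_k^2|\beta_k|^2/4}\,m_k^{-\theta_k/2}.$$
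Lemma 3 of the appendix shows, uniformly in the $\omega_k$, that
$$2\mathcal E\le T|N|^2+\sum_k(2+\theta_k^2)|\beta_k|^2(\log d_k-T)+C(n+\Omega).$$
The powers of $e^T$ cancel, except for $e^{\hbar T|N|^2/4}$. The anomalous powers of $d_k$ add up to $d_k^{\hbar(1-\theta_k)|\beta_k|^2/2}\le C$.

The $m_k$ are independent, and scaling gives $\mathbb E\,m_k^{-\theta_k/2}\le Cd_k^{-\theta_k}$. The exponents containing $h$ add up to $N\cdot h(w_0)+O(\sup|\nabla h|)$, by $\sum d_k=6\pi$ and summation by parts along the strands.

A double point has charge $\mathbf c=(2\alpha_a,0)$ and no disc. Its factor $U_a$ contains $e^{\hbar|\mathbf c|^2t/4}$, exactly as for the other points, so the same computation applies. ∎

### 5.2 Integrating over the positions

**Lemma 2.** *Let $\mathcal B=e^{\Omega/4}\prod d_k^{-1}$. Then $\int\mathcal B\,d^nx\le n^38^n$. For fixed $n$, the integral over the set where some $g_k+g_{k+1}\le2\delta$ is $o(\delta)$ as $\delta\to0$.*

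*Proof.* Since $d_k\ge\max(g_k,g_{k+1},g_{k+2})$,
$$\log\prod_k\frac{d_k}{g_k}\ge\int_0^\infty\#\{k:\ g_k\le\ell<\max(g_{k+1},g_{k+2})\}\,\frac{d\ell}\ell .$$
The indices with $g_k\le\ell<g_{k+1}$ alone contribute $\Omega/2$. Hence $\mathcal B\le e^{-\Omega/4}\prod g_k^{-1}$.

Choose the index of the largest gap. This gap lies between $2\pi/n$ and $2\pi$. Use as variables its left endpoint and the successive increments of the logarithms of the other gaps, starting from $\log2\pi$. Each increment contributes $\int e^{-|y|/4}dy=8$, for a total of at most $n^{9/4}8^{n-1}$.

Suppose now that two consecutive gaps are at most $2\delta$. For $2\delta<\ell<\max g_k$ they belong to a run of at least two gaps not exceeding $\ell$. The second last gap of this run adds one more index to the count. This improves the bound on $\mathcal B$ by a factor $n\delta/\pi$. Dominated convergence then gives $o(\delta)$. ∎

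### 5.3 Proof of (a)

There are at most $C^n$ choices of labels. At $\zeta=1$, $|\mathcal M|$ is at most $(C\sqrt\hbar)^n$ times a constant depending on the junction maps. We may assume $C\hbar\le1/4$ in (5.1).

**Finite case.** Take all $\theta_k=1$. Lemmas 1 and 2 give $|W_n|\le\text{const}\,(C\sqrt\hbar)^n$, uniformly in $\mu$ and $\phi_0$. This is summable for small $\hbar$.

**Affine case.** Cut the strands into segments at $x=0$ and at the junction abscissae. On one segment, let $N_a(k)$ be the number of letters $e_a^+$ minus the number of letters $e_a^-$ among the first $k$ points. The sum $\sum_aN_a(k)\alpha_a$ is a difference of two weights. Hence
$$N_a(k)=(n_a/n_0)N_0(k)+O(1).$$
The segment contributes $\zeta^{\deg}$, where $\deg$ is the final value of $N_0$.

If $\deg\ge0$, put $\theta_k=0$ at each point where some $N_a$ reaches a new maximum, and $\theta_k=1$ elsewhere. If $\deg<0$, use minima. For maxima, the number of selected letters of type $a$ up to position $k$ is $(n_a/n_0)\max_{k'\le k}N_0(k')+O(1)$, and likewise for minima. Since $\sum n_a\alpha_a=0$, the hypothesis of Lemma 1 holds.

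The total number $K$ of selected points is at least $\sum|\deg|$. By the inequality of the means, the product of their $d_k$ is at most $(6\pi/K)^K$. Let $R\ge1$ bound all $|\zeta|^{\pm1}$. Relative to the bound with all $\theta_k=1$, the extra factor is a constant times
$$\big(6\pi R\max_a\mu_a^{1/2}/K\big)^K,$$
which is bounded in $K$. So the series converges for all spectral parameters with the same $\hbar_0$.

**Zero mode.** In Step 1 add one disc of fixed size near $\partial\mathcal S$, for the root that maximises $\alpha_a\cdot\phi_0$. On it use $e^{-Y/2}\le C_\kappa Y^{-\kappa/2}$, with $\kappa$ arbitrary. This adds a charge $(-\kappa\alpha_a,0)$ at a fixed distance from all others. By (8.1) its interaction with them is $O(\kappa)$, independently of $n$.

The bound thus gains a factor $C_\kappa e^{-\kappa\max_a\alpha_a\cdot\phi_0}$. In the finite case $W$ is also bounded, so (3.3) converges. In the affine case $\max_a\alpha_a\cdot\phi_0\ge c|\phi_0|$ and $|N|\le C$, so $W$ decays faster than any exponential. ∎

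## 6 Crossing lines to all loops

### 6.1 Deformation invariance: proof of (b)

We may assume that the $U_a$ are bounded with compact support. Indeed, (5.1) does not involve $U_a$ outside $\mathcal S$, so a truncation there can be removed by dominated convergence.

Put $f_j^\tau=(1-\tau)f_j+\tau t_0$ and $\dot f_j=t_0-f_j$. For $\tau<1$ these strands form a diagram of size at most $\Lambda$. Write $F=PZ[\Phi]$.

**Step 1: the local identity.** Fix the labels and the order of the abscissae. The weights $U_ae^{\hbar\alpha_a\cdot\Phi}$ vary in two ways.

- They vary through the points $u_k$, with derivatives $O(|y-u_k|^{-1-C\hbar})$. These are integrable in $y$.
- In the region swept upwards by strand $j$, $\Theta$ changes from $\Theta^\circ+\pi\lambda_j$ to $\Theta^\circ-\pi\lambda_j$. The symbol $\circ$ denotes the mean of the two boundary values.

Discs of radius $O(d\tau)$ around the $u_k$ and the junctions contribute $o(d\tau)$. The inner factor in (3.1) is bounded, and it is continuous in $y$ and in the parameters because $Z$ is Lipschitz on $L^1$. We may therefore differentiate (3.1). With property (ii) this gives
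$$\partial_\tau\Big(F\prod v_k\Big)=\sum_k\partial_{x_k}\Big(is_k\dot f_{j_k}(x_k)\,F\prod_{l\ne k}v_l\Big)+2i\sum_{a,j}\oint dx\,\dot f_j\,\sin(\pi\hbar\,\alpha_a\cdot\lambda_j)\,F^{a,j}(x)\prod v_k ,\tag{6.1}$$
where, with $u=x+if_j^\tau(x)$,
$$F^{a,j}(x)=P\;U_a(u)\,e^{\hbar\alpha_a\cdot\Phi^\circ(u)}\,Z\big[\Phi+2\alpha_aG(u,\cdot)\big].$$

Let $Y_n$ be the last term of (6.1), multiplied by $\mathcal M$, summed over labels and integrated over the $n$ points. The function $F^{a,j}$ is the integrand of a configuration with a double point. By Section 5, $Y_n$ is absolutely convergent and $\sum|Y_n|<\infty$, uniformly in $\tau$.

**Step 2: boundary terms.** Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Multiply (6.1) by $\mathcal M$ and by
$$\chi_\delta=\prod_k\chi\big((g_k+g_{k+1})/\delta\big).$$
Integrate over $0\le\tau\le\tau_1<1$, and over those $x_k$ that are more than $\varepsilon$ away from each other and from the junction abscissae.

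On the support of $\chi_\delta$ no three points collide. Since $|Z|\le1$, the only singularities are factors $|u_k-u_l|^{-C\hbar}$ for pairs of equal sign. They are integrable in the interior. They are also uniformly integrable on the faces, by transversality at the junctions, except in case 2 below. As $\varepsilon\to0$ the faces contribute as follows.

1. *Points on different strands, or a point passing a junction on other strands.* The contributions of the two sides cancel by property (iii).

2. *Two points of equal sign on one strand.* The flux contains the factor $\dot f(x_k)v_{k+1}-\dot f(x_{k+1})v_k=O(\varepsilon)$. So it is $O(\varepsilon^{1-C\hbar})$ and vanishes in the limit.

3. *Two points of opposite sign on one strand.* They have no mutual modulus, and their mutual phase cancels in (4.4). So $F$ has the same limit for both orders. Since $v_k+v_{k+1}\to2$, the flux is $2i\dot fF$ for the order $e_b^-e_a^+$ and $-2i\dot fF$ for the other order. The sum is
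$$-2i\dot f\,F\,[e_a^+,e_b^-].$$
By (4.1) only $a=b$ contributes. Each remaining point has the sign of exactly one of the two, so the limit of $F$ is $F^{a,j}(x)$ for the remaining $n-2$ points. This face gives $-Y_{n-2}$, with the cutoff inserted.

4. *A point reaching a junction.* All strands there have the same $\dot f$. The limit of $F$ depends on the strand and on the side only through the last sum in (4.4), which produces the factors of (4.2). The total is proportional to $\dot f\,(J\Delta e_a^\pm-\Delta e_a^\pm J)$, which is zero.

**Step 3: summation.** Derivatives of $\chi_\delta$ contribute $\delta^{-1}o(\delta)$ by Lemmas 1 and 2. In the other terms the cutoff is removed by dominated convergence. Thus
$$W_n(\tau_1)-W_n(0)=\int_0^{\tau_1}(Y_n-Y_{n-2})\,d\tau,\qquad Y_{-1}=Y_{-2}=0 .$$
The sum over $n$ telescopes to zero.

The bounds of Section 5 are uniform up to $\tau=1$, so $W(\tau_1)\to W(1)$. At $\tau=1$ the sum over $j_k$ gives the coproduct (4.2), and we obtain a single line. The junction maps commute with all insertions on it and can be collected into $B$. ∎

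Case 4 also vanishes when $\dot f=0$. So the collapse onto $t=t_0$ is valid for arbitrary weight preserving maps, provided their junctions already lie at height $t_0$ and the maps are left in place.

### 6.2 The crossing is an R-matrix: proof of (c)

Put $\mathbb V=V\otimes V'$ and $\mathbb V'=V'\otimes V$. Collapse the diagram to a circle carrying $J$, $X_1\in\operatorname{End}\mathbb V'$ and $X_2:\mathbb V'\to\mathbb V$ at abscissae $c_0<c_1<c_2$.

Fix a root $\alpha=\alpha_a$ and write $e^\pm=\Delta e_a^\pm$. Let $\mu_b\to0$ for $b\ne a$, which removes the other letters. Take $\mu_a=\mu$, $h=-\hbar\alpha t/2$, and $U=0$ outside $\mathcal S$.

The term $W_0$ is independent of $c_0$, and $W_1=0$. For $n=2$, the phases in $P$ cancel and $P=\mu$. Lemma 1 with three of the $\theta_k$ equal to zero gives $\sum_{n\ge3}W_n=O(\mu^{3/2})$.

Hence $\lim_{\mu\to0}W_2/\mu$ is independent of $c_0$. This limit is the double integral of the trace of the ordered product of $J,X_1,X_2,e^+,e^-$. Applying $\partial_{c_0}\partial_{c_1}$ gives
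$$\sum_\pm\operatorname{Tr}\big(X_2\,[X_1,e^\mp]\,J^\pm\big)=0,\qquad J^\pm=Je^\pm-e^\pm J .$$

Take $X_1$ supported on the weight $\lambda+\alpha$ and $X_2$ on the weight $\lambda$. Only $\operatorname{Tr}(X_2e^-X_1J^+)=0$ remains. For small $\hbar$, finite dimensional $sl(2)$ theory shows that $e^-:\mathbb V'_{\lambda+\alpha}\to\mathbb V'_\lambda$ is non-zero whenever both spaces are. The products $X_2e^-X_1$ then span all maps $\mathbb V'_{\lambda+\alpha}\to\mathbb V_\lambda$. So $J^+=0$, and in the same way $J^-=0$. ∎

For simple modules of a quantum loop algebra, at generic $q$ and generic $\zeta/\zeta'$, the intertwiner
$$V(\zeta)\otimes V'(\zeta')\to V'(\zeta')\otimes V(\zeta)$$
is unique up to a scalar and invertible. It is the trigonometric R-matrix [17, 18]. Parts (b) and (c) then have the following consequences.

- **The crossing is determined**, up to that scalar. It is the R-matrix of the CWY theory on $\mathbb C^\times$ [2].
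- **The Yang–Baxter move holds in correlation functions**, since $W$ depends only on $B$.
- **The transfer matrices commute.** Two parallel circles can be exchanged by conjugating with the R-matrix. By (a) this extends to all $\zeta,\zeta'\in\mathbb C^\times$.
- **The fusion rules hold.** Parallel circles give tensor products, and traces are additive in exact sequences. So the lines satisfy all relations of the Grothendieck ring.

### 6.3 The exact loop: proof of (d)

Translate the diagram and the strip upwards in small steps. By (b), $W$ does not change. We may therefore evaluate it on a circle in a strip with $T\to\infty$. The gradient of $h$ stays bounded.

For $n\ge1$, apply Lemma 1 with $\theta_1=1-\varepsilon$ and all other $\theta_k=1$. The geometric bound of §5.3 acquires the factor
$$\exp\Big(-T\big(\varepsilon\,\beta_1\cdot p-\hbar\varepsilon^2|\beta_1|^2/4\big)\Big).$$
For small $\varepsilon$ this tends to zero. Hence $\sum_{n\ge1}W_n\to0$.

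For $n=0$ and weight $\lambda$, we have $\Theta=0$ below the circle and $\Theta=2\pi\lambda$ above it. So $Z[\Phi]\to Z(U)$ by dominated convergence. Finally $\oint dh^*=2\pi p$, which gives (4.6). ∎

For a loop enclosing only the vertex operator $V_\eta(0)$, we have $p=\frac\gamma2(Q-\eta)$. The condition on $p$ is then exactly the Seiberg bound. The trace in (4.6) does not depend on $\phi_0$, so a single loop multiplies the full correlator by
$$\operatorname{Tr}_V\,e^{-i\pi\gamma(Q-\eta)\cdot H}.$$
In Liouville theory, with $\hbar=b^2$, $Q=b+1/b$ and spin $\frac12$, this is $2\cos\pi b(Q-\eta)$. These characters are the eigenvalues assigned to Verlinde loops in [11, 12]. Here they are derived from the Lax connection.

For $\eta=0$ and a closed braid with R-matrices at the crossings, the factor is
$$\operatorname{Tr}\big(B\,q^{-2\rho\cdot H}e^{-2\pi i\rho^\vee\cdot H}\big).$$
For simple labels the last exponential is an overall sign. The factor is thus, up to this sign, the Reshetikhin–Turaev invariant of the framed closure [19].

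## 7 Conclusion

The line operators proposed in [1] exist beyond perturbation theory, for all finite and affine Toda models. They are invariant under deformations, their crossings are quantum group intertwiners, and in the conformal case a loop around one vertex operator has a closed form. The cancellation in §6.1 also relates the Lax coefficients to the bulk coupling. In terms of Chevalley generators, the product of the two coefficients, which is the coupling $\kappa$ of [1] up to sign, is $\mu_a\sin(\pi\hbar|\alpha_a|^2/2)$.

The result has several limits. The threshold $\hbar_0$ depends on the modules and on the size of the diagram, and we have not optimised it. We treat closed braids in a round annulus, and the statements concern Euclidean correlation functions. The affine theory has an arbitrary but finite infrared cutoff. The scalar normalisation of a crossing is not fixed. Finally, we work in the 2d theory throughout and do not quantise the 4d theory with its defects.

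## 8 Appendix: the electrostatic estimate

We keep the notation of §5.1. Call the point charges and the disc charges *objects*. An object $o$ has total charge $\mathbf c_o$, and we put $d_o=d_k$ for both objects attached to $k$. Let $\sigma$ be the sum of all the charge distributions. Its total charge is $(N,0)$.

**Lemma 3.** *For any probability measures $\omega_k$ on $D_k'$,*
$$2\mathcal E\le T|N|^2+\sum_o|\mathbf c_o|^2(\log d_o-T)+C(n+\Omega).$$

*Proof.* Replacing $G$ by $G-T$ accounts exactly for the terms containing $T$. By translation we may then take $T=0$.

**Step 1: bounded local charge.** Let $|\Psi|\le1$ and $|\nabla\Psi|\le1/\ell$. Suppose either that $\ell=1$, or that $\ell<1$ and $\Psi$ is supported in a disc of radius $\ell$. We claim that
$$\Big|\int\Psi\,d\sigma\Big|\le C.\tag{8.1}$$
Write
$$\sigma=\sum_k\big((1-\theta_k)\beta_k,\;s_k\beta_k\big)\,\delta_{u_k}+\sum_k(\theta_k\beta_k,0)\,(\delta_{u_k}-\omega_k).$$

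The coefficients of the first sum have bounded partial sums along each strand. For the first component this is the hypothesis of Lemma 1. For the second it holds because the weights are bounded. The variation of $\Psi$ along a strand is at most $C$, so summation by parts bounds this sum.

If $\ell=1$, the second sum is at most $C\sum d_k$. Let $\ell<1$. A term with $d_k\le\ell$ is at most $Cd_k/\ell$, and it vanishes unless $x_k$ is within $C\ell$ of the support. The corresponding $d_k$ add up to at most $C\ell$.

Among the terms with $d_k>\ell$, boundedly many have $u_k$ in the support, because $x_{k+3}-x_k>\ell$. Boundedly many have $D_k$ meeting the support, because these discs have disjoint projections on the $x$-axis of length at least $c\ell$. This proves (8.1).

**Step 2: decomposition into scales.** We use a standard decomposition of the Coulomb kernel, in the spirit of [20]. Let $\psi$ be smooth, radial and supported in the unit disc, with $\int\psi^2=1$. Put
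$$K_\ell(w,w')=\ell^{-2}\int\psi\Big(\frac{w-y}\ell\Big)\psi\Big(\frac{w'-y}\ell\Big)\,d^2y .$$
Then $G=\int_0^1K_\ell\,d\ell/\ell+G_1$, with $G_1$ smooth on $\mathcal S\times\mathcal S$. Applying (8.1) in each variable bounds $\iint G_1\,d\sigma\cdot d\sigma$ by $C$. Removing the self terms costs $Cn$.

Let $r_o$ be the distance in the $x$-direction from $o$ to the other objects. It is comparable to $\min(g_{k-1},g_k)$ for a point, and to $d_k$ for a disc. Hence
$$\sum_o|\log r_o-\log d_o|\le C(n+\Omega).\tag{8.2}$$

An object with $r_o>2\ell$ has no mutual interaction through $K_\ell$. Let $\sigma_\ell$ be the sum of the other objects. Each has diameter at most $Cr_o$. So the contribution of scale $\ell$ to $2\mathcal E$ is
$$\ell^{-2}\int\Big|\int\psi\Big(\frac{w-y}\ell\Big)d\sigma_\ell(w)\Big|^2d^2y-\sum_{r_o\le2\ell}|\mathbf c_o|^2\big(1+O(r_o/\ell)\big).\tag{8.3}$$
The last sum, with its sign, integrates against $d\ell/\ell$ to $\sum|\mathbf c_o|^2\log r_o+O(n)$.

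**Step 3: counting.** A disc of radius $\ell$ that meets an omitted object meets no other object. So the inner integral in (8.3) is either zero or equal to the same integral against $\sigma$. By (8.1) it is bounded by $C$.

It vanishes unless $y$ is within $C\ell$ of a strand and $x_y$ is within $C\ell$ of a gap of length at most $C\ell$. The first term of (8.3) is therefore at most a constant times
$$\sum_{g_k\le C\ell}\frac{g_k}\ell+\#\{k:\ g_k\le C\ell<g_{k+1}\}+\mathbf 1_{\{\max g_k\le C\ell\}}.$$
The last two terms count the runs of consecutive short gaps. Against $d\ell/\ell$ on $(0,1)$, the three terms integrate to at most $Cn$, $\Omega/2$ and $\log(Cn)$. Together with (8.2) this proves the lemma. ∎
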